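\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1.}\ }

\title{Undecidability of Hilbert's Tenth Problem\\ for Three Quadratic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether three quadratic equations with
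integer coefficients have a common solution in the integers, or in the natural
numbers. A single quadratic equation is decidable, by theorems of Siegel and of
Grunewald and Segal. To our knowledge, undecidability was previously available
only for the much larger systems obtained from universal Diophantine equations.
We show more precisely that every recursively enumerable relation is a coordinate
projection of the integer points of an intersection of three quadrics.

The proof resembles the compression scheme of Barros, Cadilhac, and P\'erez for
Presburger arithmetic with divisibility. A ladder of unknowns supplies
multiplication by a large number, and all tests become digits of one equation
in that base. Here the multiplier is itself an unknown, and three quadratic
equations force arbitrarily many rungs to have it as their common quotient.
The same three equations also test the digits. The reduction runs in polynomial
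time and is a bijection on integer solutions.

It follows that one quadratic and one cubic equation are undecidable, as are
integer programming with three quadratic inequalities and the knapsack problem
in a product of three Heisenberg groups and a free abelian group.

Among all patterns of degrees, only two quadratic equations and one cubic
equation remain open. We do not decide these cases. We prove that they admit no
ladder over the reals, so the ladder used here is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Solvability of one quadratic equation is decidable over $\Z$~\cite{Siegel} and
over $\N$, also in the presence of linear constraints~\cite{GS}. Solvability of
finite systems of quadratic equations is undecidable. This follows from the
theorem of Davis, Putnam, Robinson, and Matiyasevich~\cite{DPR,Mat} and Skolem's
device of naming every product by a new unknown~\cite{Skolem}. Summing squares
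then gives an undecidable single equation of degree four.

Skolem's device spends one equation on each multiplication. Applied to a universal
equation, it shows that some fixed number of quadratic equations is already
undecidable. Jones's universal system can be checked with one hundred additions
and multiplications~\cite{Jones}, which bounds this number by about one hundred.
Recent explicit bounds over $\Z$ concern the degree and the number of
unknowns~\cite{BDHMS}.

The number of quadratic constraints matters in optimization and in group theory.
Integer programming with one quadratic inequality is in NP~\cite{DDM}, while
quadratically constrained integer programming in general is
undecidable~\cite{Jeroslow}; see~\cite{Koeppe} for a survey. In the knapsack
problem for a product of Heisenberg groups, each factor contributes one quadratic
equation. One factor is decidable, and sufficiently many are not~\cite{KLZ}.

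The question is how far beyond one equation decidability extends. We show that it
fails at three. The proof is in Section~\ref{sec:undecidability}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $D$ be $\Z$ or $\N$. For every recursively enumerable set $A\subseteq D^p$
there are $r\ge0$ and polynomials $q_1,q_2,q_3\in\Z[a_1,\dots,a_p,w_1,\dots,w_r]$
of total degree at most two such that, for all $a\in D^p$,
\[
 a\in A\quad\Longleftrightarrow\quad
 \exists w\in D^r\colon\ q_1(a,w)=q_2(a,w)=q_3(a,w)=0 .
\]
In particular, solvability of three quadratic equations over $D$ is undecidable,
already for some fixed number of unknowns.
\end{theorem}

\paragraph{Overview of the reduction.}
We start from quadratic equations $f_1(z)=\dots=f_m(z)=0$ and combine them into one
equation $\E(\lambda,z)=0$, in which the tests are digits in base $\lambda^2$.
This equation forces $\lambda$ to be so large that the digits cannot interfere.
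It has high degree in $\lambda$, but it is a quadratic form $Q$ in a vector $X$
whose coordinates are the products $\lambda^jz_i$ and the powers $\lambda^j$.

We treat these coordinates as independent unknowns. Let $Y$ be obtained from $X$ by
moving every coordinate one rung up, from exponent $j$ to exponent $j+1$. The
unknowns have their intended values exactly when $Y$ is parallel to $X$. We choose
$Q$ to be a positive definite form minus one square. For such a form, the equations
\begin{equation}\label{eq:three}
 Q(X)=0,\qquad Q(Y)=0,\qquad Q(X+Y)=0
\end{equation}
force $X$ and $Y$ to be parallel. The first of them then says $\E(\lambda,z)=0$.

\paragraph{Consequences of the reduction.}
A \emph{degree pattern} is a tuple $(d_1,\dots,d_s)$ of positive integers. A system
has this pattern if it consists of $s$ equations, the $i$th of degree at most $d_i$.
The \emph{excess} of the pattern is $\sum_i(d_i-1)$.

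\begin{corollary}\label{cor:patterns}
For every degree pattern of excess at least three, solvability over $\Z$ and over
$\N$ is undecidable. This includes one quadratic together with one cubic equation.
\end{corollary}

Patterns of excess at most one are decidable~\cite{Siegel,GS}. Apart from linear
equations, the patterns left open are therefore $(2,2)$ and $(3)$.

\begin{corollary}\label{cor:ip}
Solvability of three quadratic inequalities over $\N$ is undecidable, even if two
of them define convex subsets of the nonnegative orthant.
\end{corollary}

One nonconvex constraint is necessary, since the existence of an integer point in a
convex semialgebraic set is decidable~\cite{KP}.

Let $\Heis$ be the group of upper unitriangular $3\times3$ integer matrices. The
\emph{knapsack problem} of a group asks, given elements $g_1,\dots,g_t,g$, whether
$g_1^{y_1}\cdots g_t^{y_t}=g$ for some $y\in\N^t$. K\"onig, Lohrey, and Zetzsche
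proved it decidable in $\Heis\times\Z^e$ and undecidable in $\Heis^d\times\Z^e$ for
sufficiently large $d$ and $e$~\cite{KLZ}. Appendix~\ref{app:knapsack} gives $d=3$.

\begin{corollary}\label{cor:knapsack}
For some $e$, the knapsack problem of $\Heis^3\times\Z^e$ is undecidable.
\end{corollary}

\paragraph{Relation to arithmetic with divisibility.}
The plan of the proof resembles that of the NEXP-hardness proof of Barros, Cadilhac, and
P\'erez for existential Presburger arithmetic with divisibility~\cite{BCP}. They use
a ladder of constraints to multiply by a number too large to write. They obtain
products by making two constraints share a quotient. Finally, they pack exponentially
many tests into the digits of one equation with target zero.

We compress the number of equations, where they compress the size of a formula. Their
multiplier is a constant, and each rung of their ladder costs further divisibility
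atoms. Our multiplier is an unbounded unknown, and further rungs cost no equations.
None of their theorems is needed below.

Two ingredients are classical. Coding many conditions as digits in a large variable
base is standard in work on Hilbert's tenth problem, notably that of Matiyasevich and
Robinson~\cite{MR} and Jones~\cite{Jones}. The parallelism forced by~\eqref{eq:three}
is the equality case of the Cauchy--Schwarz inequality. Our contribution is a single
form $Q$ that both builds the ladder and tests the digits.

\section{Background and Technical Overview}\label{sec:overview}

We describe the two parts of the construction and state the intermediate results.
Their proofs are in Sections~\ref{sec:ladder}, \ref{sec:encoding},
and~\ref{sec:threshold}.

\subsection{One Quotient for All Rungs}

The usual definition of $\ell_i=\lambda^i$ for $i\le d$ takes $d-1$ quadratic equations.
Equivalently, the two vectors
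\[
 X=(1,\ell_1,\dots,\ell_{d-1}),\qquad Y=(\ell_1,\ell_2,\dots,\ell_d)
\]
must be parallel. Parallelism can be certified by three lengths, whatever the
dimension. Let $\|\cdot\|$ be a Euclidean norm and $\tau$ a linear form. If
$\|X\|=\tau(X)$, $\|Y\|=\tau(Y)$, and $\|X+Y\|=\tau(X+Y)$, then the triangle inequality
is tight, so $X$ and $Y$ are parallel. Squaring gives three quadratic equations.

The intended vectors must also satisfy these equations. Thus the length of
$(1,\lambda,\dots,\lambda^{d-1})$ has to be a polynomial in $\lambda$. For $d=2k+1$,
binomial weights achieve this:
\[
 \sum_{i=0}^{2k}\binom{2k}{i}(\lambda^i)^2=\bigl((1+\lambda^2)^k\bigr)^2 .
\]

\subsection{From a Quadratic System to Three Equations}

Digit separation normally needs an inequality saying that the base exceeds the digits.
Over $\Z$, that inequality would cost a fourth equation. We avoid it by using the digits
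\[
 e_j=4H(1+\|z\|^2)+f_j(z)-\lambda\qquad(0\le j\le m),
\]
where $f_0=0$ and $H$ bounds the size of the coefficients. If $\lambda$ is much smaller than
$4H(1+\|z\|^2)$, all digits are positive. If it is much larger, all are negative. Hence
$\sum_je_j\lambda^{2j}=0$ already implies that every digit is smaller than the base.

The term $4H(1+\|z\|^2)$ has a second use. It makes the quadratic part of each digit
positive definite, so the packed equation can be absorbed into the norm that defines
the ladder. This gives the following statement, proved in Section~\ref{sec:encoding}.

\begin{theorem}[Three-equation normal form]\label{thm:normal}
Let $S$ be a system of $m\ge1$ quadratic equations in unknowns $z=(z_1,\dots,z_n)$.
One can construct in polynomial time three quadratic equations in $z$ and at most
$(m+1)(n+2)+2$ further unknowns whose set of integer solutions is
\[
 \{(z,\varphi(z)) : z\in\Z^n\text{ solves }S\},
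\]
where $\varphi$ is a polynomial map with nonnegative integer coefficients.
\end{theorem}

\subsection{The Threshold for Ladders}

Write $C_d=\{(t,t^2,\dots,t^d):t\in\R\}$ for the moment curve. Three quadratic
equations define $C_{2k+1}$ over the reals, for every $k\ge1$
(Lemma~\ref{lem:ladder}). In Section~\ref{sec:threshold} we show that excess two cannot
define even $C_4$, regardless of auxiliary unknowns and linear inequalities.

\begin{proposition}[No ladder of excess two]\label{prop:threshold}
Let $V\subseteq\R^n$ be the real zero set of two polynomials of degree at most two, or of
one polynomial of degree at most three. Let $\Pi\subseteq\R^n$ be a convex polyhedron and
$\pi\colon\R^n\to\R^4$ an affine map. If $\pi(V\cap\Pi)\subseteq C_4$, then $\pi(V\cap\Pi)$
is finite.
\end{proposition}

\paragraph{Discussion.}
Proposition~\ref{prop:threshold} concerns real solutions and gives no algorithm for the
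patterns $(2,2)$ and $(3)$. It shows that a ladder for either pattern would have to use
integrality in an essential way. Our packing step does use integrality, so the results
here say nothing about rational solutions.

\section{Preliminaries and Quadratic Representations}\label{sec:prelim}

\paragraph{Conventions.}
The set $\N$ contains zero. Except in Proposition~\ref{prop:threshold}, polynomials have
integer coefficients, written in binary. A \emph{quadratic equation} has total degree at
most two, and a \emph{quadratic form} is homogeneous. From now on $\|\cdot\|$ is the
standard Euclidean norm. For a system $S$, the set of its integer solutions is $\Sol(S)$.
We put $\lambda^0=1$ also for $\lambda=0$.

\begin{theorem}[Davis, Putnam, Robinson, Matiyasevich~\cite{DPR,Mat}]\label{thm:dprm}
For every recursively enumerable $A\subseteq\N^p$ there is a polynomial $F(a,y)$ such that
$A=\{a\in\N^p:\exists y\in\N^r\ F(a,y)=0\}$.
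\end{theorem}

The next lemma is Skolem's reduction~\cite{Skolem}, in the form we need.

\begin{lemma}[Quadratic representations]\label{lem:skolem}
Let $D$ be $\Z$ or $\N$. Every recursively enumerable $A\subseteq D^p$ is the projection,
onto the first $p$ coordinates, of the solutions over $D$ of a finite system of quadratic
equations.
\end{lemma}

\begin{proof}
For $D=\N$, take $F$ from Theorem~\ref{thm:dprm}. Build each monomial of $F$ one factor at
a time, with a new unknown $u$ and an equation $u=vw$ for every multiplication. The
equation $F=0$ becomes linear, and the new unknowns take nonnegative values.

For $D=\Z$, apply the first case to $\{(b,c)\in\N^{2p}:b-c\in A\}$. Require every unknown of
the resulting system to be a sum of four squares of new unknowns. By Lagrange's theorem, this
expresses nonnegativity. Then add unknowns $a$ and the equations $a=b-c$.
\end{proof}

\section{A Shared Quotient as a Compressor}\label{sec:ladder}

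This section works over the reals. Integrality enters only in
Section~\ref{sec:encoding}.

\subsection{Cone Forms}

\begin{definition}[Cone form]
A \emph{cone form} on $\R^d$ is a quadratic form given as $Q=P-\tau^2$, where $P$ is a
positive definite quadratic form and $\tau$ is a linear form. Its polar form is
$B(X,Y)=Q(X+Y)-Q(X)-Q(Y)$.
\end{definition}

\begin{lemma}[Shared quotient]\label{lem:shared}
Let $Q=P-\tau^2$ be a cone form on $\R^d$, and let $X,Y\in\R^d$ with $X\ne0$. The following
conditions are equivalent.
\begin{enumerate}
\item[(i)] $Q(X)=0$, and $Y=\lambda X$ for some $\lambda\in\R$.
\item[(ii)] $Q(X)=Q(Y)=Q(X+Y)=0$.
\item[(iii)] $Q(X)=0$ and $\tau(X)Q(Y)=\tau(Y)B(X,Y)$.
\end{enumerate}
If $\tau(X)\ge0$ and $\tau(Y)\ge0$, they are also equivalent to
\begin{enumerate}
\item[(iv)] $Q(X)\le0$, $Q(Y)\le0$, and $Q(X+Y)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Homogeneity of $Q$ shows that (i) implies (ii). Under (ii) we have $B(X,Y)=0$, so (iii)
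holds.

Assume (iii), and put $u=\tau(X)$ and $v=\tau(Y)$. Since $u^2=P(X)>0$, we have $u\ne0$. The
vector $Z=vX-uY$ satisfies $\tau(Z)=0$. Therefore
\[
 P(Z)=Q(Z)=v^2Q(X)-uvB(X,Y)+u^2Q(Y)=u\bigl(uQ(Y)-vB(X,Y)\bigr)=0 .
\]
As $P$ is positive definite, $Z=0$. Thus $Y=(v/u)X$, which is (i).

Condition (ii) implies (iv). Conversely, assume (iv) and $u,v\ge0$. The triangle inequality
for the norm $\sqrt P$ gives
\[
 u+v\le\sqrt{P(X+Y)}\le\sqrt{P(X)}+\sqrt{P(Y)}\le u+v .
\]
Equality holds throughout. Since $\sqrt{P(X)}\le u$ and $\sqrt{P(Y)}\le v$, both of these are
equalities too, and (ii) follows.
\end{proof}

Condition (i) contains the equation $Q(X)=0$ in addition to parallelism. This equation will
carry the system to be encoded. We first choose a form for which it holds automatically.

\subsection{The Binomial Ladder}

For $k\ge1$ and $\ell=(\ell_0,\dots,\ell_{2k})$, define
\[
 P_k(\ell)=\sum_{i=0}^{2k}\binom{2k}{i}\ell_i^2,
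 \qquad
 \tau_k(\ell)=\sum_{i=0}^{k}\binom{k}{i}\ell_{2i}.
\]
By the binomial theorem,
\begin{equation}\label{eq:binomial}
 P_k(1,\lambda,\dots,\lambda^{2k})=(1+\lambda^2)^{2k}
 =\tau_k(1,\lambda,\dots,\lambda^{2k})^2 .
\end{equation}

\begin{lemma}[Binomial ladder]\label{lem:ladder}
Put $Q=P_k-\tau_k^2$, $X=(1,\ell_1,\dots,\ell_{2k})$, and $Y=(\ell_1,\dots,\ell_{2k+1})$. The
set of real solutions $(\ell_1,\dots,\ell_{2k+1})$ of~\eqref{eq:three} is $C_{2k+1}$.
\end{lemma}

\begin{proof}
The relation $Y=\lambda X$ holds exactly when $\ell_i=\lambda^i$ for all $i$. In that case
$Q(X)=0$ by~\eqref{eq:binomial}. Apply Lemma~\ref{lem:shared}.
\end{proof}

\begin{example}[The twisted cubic]
For $k=1$ we have $Q=2(\ell_1^2-\ell_0\ell_2)$. The equations $Q(X)=Q(Y)=B(X,Y)=0$ read
$\ell_1^2=\ell_2$, $\ell_2^2=\ell_1\ell_3$, and $\ell_1\ell_2=\ell_3$. These are the familiar
three quadrics through the twisted cubic. For larger $k$ the complex zero set has large
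dimension, but its real points still form a curve.
\end{example}

\section{Encoding a Quadratic System}\label{sec:encoding}

We now prove Theorem~\ref{thm:normal}. Fix a system $S$ of quadratic equations
$f_1(z)=\dots=f_m(z)=0$ in $n$ unknowns, and put $f_0=0$ and $\hat z=(1,z_1,\dots,z_n)$.

\subsection{Combining All Equations into One}

Let $\hat f_j$ be the quadratic form on $\R^{n+1}$ with $\hat f_j(\hat z)=f_j(z)$. Let $H$ be the
least positive integer that bounds, for every $j$, the sum of the absolute values of the
coefficients of $f_j$. Every quadratic monomial in $x$ has absolute value at most $\|x\|^2$, so
$|\hat f_j(x)|\le H\|x\|^2$. The forms
\[
 G_j(x)=4H\|x\|^2+\hat f_j(x)\qquad(0\le j\le m)
\]
therefore satisfy
\begin{equation}\label{eq:sandwich}
 3H\|x\|^2\le G_j(x)\le5H\|x\|^2\qquad(x\in\R^{n+1}).
\end{equation}
Define
\[
 \E(\lambda,z)=\sum_{j=0}^m\bigl(G_j(\hat z)-\lambda\bigr)\lambda^{2j}.
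\]

\begin{lemma}[Self-bounding packing]\label{lem:packing}
For $\lambda\in\Z$ and $z\in\Z^n$,
\[
 \E(\lambda,z)=0\quad\Longleftrightarrow\quad
 z\in\Sol(S)\ \text{ and }\ \lambda=4H(1+\|z\|^2).
\]
\end{lemma}

\begin{proof}
Put $s=\|\hat z\|^2=1+\|z\|^2$ and $e_j=G_j(\hat z)-\lambda$. Then $e_0=4Hs-\lambda$ and
$e_j-e_0=f_j(z)$. The right-hand condition thus says that all $e_j$ vanish, and it implies
$\E(\lambda,z)=0$. For the converse, suppose that $\E(\lambda,z)=0$.

\step{Size of the base}
The weights $\lambda^{2j}$ are nonnegative, and the weight of $e_0$ is one. If $\lambda<3Hs$, then
every $e_j$ is positive by~\eqref{eq:sandwich}, and $\E(\lambda,z)\ge e_0>0$. If $\lambda>5Hs$, then
every $e_j$ is negative, and $\E(\lambda,z)\le e_0<0$. Hence $\lambda$ lies in $[3Hs,5Hs]$, as does
every $G_j(\hat z)$. Consequently $\lambda\ge3$ and
\[
 |e_j|\le2Hs<\lambda<\lambda^2\qquad(0\le j\le m).
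\]

\step{Separation of the digits}
Suppose some $e_j$ is nonzero, and take the least such $j$. Dividing $\E(\lambda,z)=0$ by
$\lambda^{2j}$ shows that $\lambda^2$ divides $e_j$. This contradicts $0<|e_j|<\lambda^2$.
\end{proof}

\subsection{Writing the Packed Equation as a Cone Form}

The terms $\lambda^{2j}G_j(\hat z)=G_j(\lambda^j\hat z)$ are already positive definite in the
ladder coordinates. The terms $-\lambda^{2j+1}$ are not. We dominate them by a multiple of
$P_k$ and cancel that multiple with one square, using~\eqref{eq:binomial}.

Put $k=\lceil(m+1)/2\rceil$, so that $m+1\le2k\le m+2$. Consider vectors
\[
 (x_0,\dots,x_m;\ \ell_0,\dots,\ell_{2k})\in(\R^{n+1})^{m+1}\times\R^{2k+1}.
\]
On this space define
\begin{equation}\label{eq:form}
 P=\sum_{j=0}^mG_j(x_j)+4P_k(\ell)-\sum_{j=0}^m\ell_j\ell_{j+1},
 \qquad
 \tau=2\tau_k(\ell),
 \qquad
 Q=P-\tau^2 .
\end{equation}
The \emph{ladder vector} of $(\lambda,z)$ is
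\[
 L(\lambda,z)=(\hat z,\lambda\hat z,\dots,\lambda^m\hat z;\ 1,\lambda,\dots,\lambda^{2k}).
\]

\begin{lemma}[Cone form of a system]\label{lem:form}
The form $P$ is positive definite, and $Q(L(\lambda,z))=\E(\lambda,z)$.
\end{lemma}

\begin{proof}
From $|\ell_j\ell_{j+1}|\le(\ell_j^2+\ell_{j+1}^2)/2$ we get
$\sum_{j=0}^m\ell_j\ell_{j+1}\le\|\ell\|^2\le P_k(\ell)$. Together with~\eqref{eq:sandwich}, this gives
\[
 P\ge3H\sum_{j=0}^m\|x_j\|^2+3\|\ell\|^2 .
\]
At the ladder vector, $4P_k(\ell)$ and $\tau^2$ cancel by~\eqref{eq:binomial}. What remains is
\[
 \sum_{j=0}^m\lambda^{2j}G_j(\hat z)-\sum_{j=0}^m\lambda^{2j+1}=\E(\lambda,z).\qedhere
\]
\end{proof}

\subsection{The Three-Equation Normal Form}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Besides $z$, take vector unknowns $x_1,\dots,x_{m+1}$, each with $n+1$ coordinates, and scalar
unknowns $\ell_1,\dots,\ell_{2k+1}$. Put
\begin{equation}\label{eq:XY}
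 \begin{aligned}
 X&=(\hat z,x_1,\dots,x_m;\ 1,\ell_1,\dots,\ell_{2k}),\\
 Y&=(x_1,x_2,\dots,x_{m+1};\ \ell_1,\ell_2,\dots,\ell_{2k+1}).
 \end{aligned}
\end{equation}
The output is the system~\eqref{eq:three}, with $Q$ from~\eqref{eq:form}. Every coordinate of $X$
and $Y$ is an unknown or the constant one, so its three equations are quadratic.

\step{Soundness}
Take an integer solution. The vector $X$ is nonzero, and $Q$ is a cone form by
Lemma~\ref{lem:form}. Lemma~\ref{lem:shared} gives $Y=\lambda X$ for some real $\lambda$. Comparing
the first coordinates after the semicolons gives $\lambda=\ell_1\in\Z$. Comparing the other
coordinates gives, by induction,
\begin{equation}\label{eq:rungs}
 x_j=\lambda^j\hat z\quad(1\le j\le m+1),
 \qquad
 \ell_i=\lambda^i\quad(1\le i\le2k+1).
\end{equation}
Thus $X=L(\lambda,z)$, and $\E(\lambda,z)=Q(X)=0$. By Lemma~\ref{lem:packing}, $z\in\Sol(S)$ and
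$\lambda=4H(1+\|z\|^2)$. Substituting this value in~\eqref{eq:rungs} expresses the new unknowns as
polynomials in $z$ with nonnegative integer coefficients. These polynomials define $\varphi$.

\step{Completeness}
Let $z\in\Sol(S)$, put $\lambda=4H(1+\|z\|^2)$, and assign the new unknowns by~\eqref{eq:rungs}.
Then $Y=\lambda X$, and $Q(X)=\E(\lambda,z)=0$ by Lemmas~\ref{lem:form} and~\ref{lem:packing}. All
three equations hold by Lemma~\ref{lem:shared}.

\step{Size}
There are $(m+1)(n+1)+2k+1\le(m+1)(n+2)+2$ new unknowns. The binomial coefficients have $O(m)$
bits, and $H$ has polynomial length. The three polynomials can therefore be expanded in
polynomial time.
\end{proof}

\begin{remark}
The map $z\mapsto(z,\varphi(z))$ is a bijection between the integer solution sets, and it restricts
to a bijection between the nonnegative solutions. The normal form thus also preserves the number
of solutions over $\Z$ and over $\N$.
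\end{remark}

\begin{remark}
Every real solution of the output is singular. Indeed, fix a solution and its quotient $\lambda$.
The polynomial $Q(Y-\lambda X)$ is a nontrivial linear combination of the three left-hand sides, and
its gradient vanishes where $Y=\lambda X$. There is consequently no conflict with local-to-global
theorems for few quadrics in many unknowns, such as Birch's~\cite{Birch}, which assume a
nonsingular real solution.
\end{remark}

\section{Undecidability of Three Quadratic Equations}\label{sec:undecidability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:skolem}, $A$ is a coordinate projection of the solutions over $D$ of a quadratic
system $S$. Apply Theorem~\ref{thm:normal}, counting the parameters $a$ among the unknowns $z$. Since
$\varphi$ has nonnegative coefficients, the solutions of the output over $D$ are the pairs
$(z,\varphi(z))$ for which $z$ solves $S$ over $D$. Their projection onto $a$ is $A$.

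Now take $A\subseteq D$ recursively enumerable and not recursive. Substituting a value for $a$ gives
three quadratic equations in a fixed number of unknowns, solvable over $D$ exactly when $a\in A$.
\end{proof}

The first two corollaries use the other equivalent conditions of Lemma~\ref{lem:shared}. In both
proofs, $Q$, $X$, and $Y$ are given by~\eqref{eq:form} and~\eqref{eq:XY}.

\begin{proof}[Proof of Corollary~\ref{cor:patterns}]
The pattern $(2,2,2)$ is covered by Theorem~\ref{thm:main}, and summing squares gives the pattern
$(4)$. By Lemma~\ref{lem:shared}(iii), the system~\eqref{eq:three} has the same solutions as
\[
 Q(X)=0,\qquad \tau(X)Q(Y)-\tau(Y)B(X,Y)=0,
\]
which has pattern $(2,3)$.

Consider any pattern of excess at least three. If its largest entry is two, it has three entries
equal to two. If its largest entry is three, it has a second entry that is at least two. Otherwise
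it has an entry that is at least four. In each case one of the three undecidable patterns fits, and
the unused equations are taken to be $0=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ip}]
The form $\tau$ has nonnegative coefficients, so $\tau(X)\ge0$ and $\tau(Y)\ge0$ on the nonnegative
orthant. There, by Lemma~\ref{lem:shared}(iv), the system~\eqref{eq:three} is equivalent to
\[
 Q(X)\le0,\qquad Q(Y)\le0,\qquad Q(X+Y)\ge0 .
\]
On the orthant, the first two inequalities read $\sqrt{P(X)}\le\tau(X)$ and $\sqrt{P(Y)}\le\tau(Y)$.
These are second-order cone constraints, and hence convex.
\end{proof}

\begin{remark}
Three equations $q_1=q_2=q_3=0$ in integer unknowns are equivalent to the single equation
$q_1+\sqrt[3]{2}\,q_2+\sqrt[3]{4}\,q_3=0$. Siegel's theorem therefore fails for one quadratic equation
with coefficients in $\Z[\sqrt[3]{2}]$ and unknowns in $\Z$.
\end{remark}

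\section{Ladders Require Excess Three}\label{sec:threshold}

A nonsingular real solution has too many nearby solutions for their image to lie on a curve. All
solutions of a ladder must therefore be singular. At excess two, singular points are too rigid. For
cubics, this is the classical fact that the line through two singular points lies on the hypersurface.

\begin{proof}[Proof of Proposition~\ref{prop:threshold}]
The polyhedron $\Pi$ is the union of the relative interiors of its finitely many faces. After
restricting to the affine hull of a face, it suffices to prove the statement with an open convex
set $U$ in place of $\Pi$. Suppose that $\pi(V\cap U)$ is an infinite subset of $C_4$.

We use two properties of $C_4$. Any five of its points are affinely independent, by the Vandermonde
determinant, so the linear part of $\pi$ is surjective. Also, $C_4$ contains no segment of positive
length. Since $U$ is convex, it follows that
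\begin{equation}\label{eq:noline}
 \text{if $x,y\in V\cap U$ and $\pi(x)\ne\pi(y)$, then the line through $x$ and $y$ is not contained in $V$.}
\end{equation}

\step{All points are singular}
Suppose the gradients of the defining polynomials are linearly independent at some $x\in V\cap U$.
Near $x$, the set $V$ is then a manifold of codimension at most two. By surjectivity, the differential
of $\pi|_V$ at $x$ has rank at least two. But on $V\cap U$ we have $\pi=(\pi_1,\pi_1^2,\pi_1^3,\pi_1^4)$,
so this rank is at most one. Hence the gradients are dependent at every point of $V\cap U$.

\step{One polynomial of degree at most three}
Choose $x,y\in V\cap U$ with different images. The polynomial and its gradient vanish at both points.
Its restriction to the line through them has two double roots and degree at most three, so it is zero.
This contradicts~\eqref{eq:noline}.

\step{Two polynomials of degree at most two}
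Call them $f_1,f_2$. Choose $x_1,x_2,\ldots\in V\cap U$ with pairwise different images. For each $i$
there is a nonzero $\mu_i\in\R^2$ such that $g_i=\mu_{i1}f_1+\mu_{i2}f_2$ has zero gradient at $x_i$.
For $j\ne i$, the restriction of $g_i$ to the line through $x_i$ and $x_j$ has a double root and one
further root, so it is zero. The same holds for $g_j$. If $\mu_i$ and $\mu_j$ were independent, then
$f_1$ and $f_2$ would vanish on this line, contrary to~\eqref{eq:noline}.

Thus all $\mu_i$ are proportional, and the gradient of $g_1$ vanishes at every $x_i$. Being affine, it
vanishes on the affine hull $W$ of these points. Hence $g_1$ is constant on $W$, with value
$g_1(x_1)=0$. Choose a combination $h$ of $f_1,f_2$ whose coefficient vector is independent of $\mu_1$.
Then $V\cap W$ is the zero set of the single polynomial $h|_W$, and $V\cap W\cap U$ has infinite image.
This contradicts the one-polynomial case, applied in $W$.
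\end{proof}

\subsection*{AI-usage Disclosure}
The proofs and the text were produced by an AI system. They have not been refereed.

\appendix

\section{Proof of the Knapsack Corollary}\label{app:knapsack}

We use the translation of K\"onig, Lohrey, and Zetzsche~\cite{KLZ}, in which commutators compute
products and abelian coordinates equate exponents. We check that one Heisenberg factor suffices for an
entire quadratic polynomial.

Let $\alpha$, $\beta$, $\gamma\in\Heis$ be the elementary matrices with an entry one in positions
$(1,2)$, $(2,3)$, and $(1,3)$, respectively. Then $\gamma$ has infinite order, and
\[
 \alpha^x\beta^y\alpha^{-x}\beta^{-y}=\gamma^{xy}\qquad(x,y\in\Z).
\]

\begin{proof}[Proof of Corollary~\ref{cor:knapsack}]
Fix a recursively enumerable set $A\subseteq\N$ that is not recursive. By Theorem~\ref{thm:main}, there
are quadratic $q_1,q_2,q_3\in\Z[w_1,\dots,w_s]$ such that $a\in A$ exactly when they have a common zero in
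$\N^s$ with $w_1=a$.

\step{Quadratic terms}
Form a product in $\Heis^3$ that begins with the trivial factors $1^{w_1}\cdots1^{w_s}$. For each monomial
$cw_uw_v$ of $q_i$, append
\[
 (\alpha^c)^{w_u}\,\beta^{w_v}\,(\alpha^{-c})^{w_u}\,(\beta^{-1})^{w_v}
\]
in the $i$th copy of $\Heis$. For each monomial $cw_u$ of $q_i$, append $(\gamma^c)^{w_u}$ in that copy. The
result has the form $g_1^{w_{\iota(1)}}\cdots g_t^{w_{\iota(t)}}$, where $\iota(j)=j$ for $j\le s$. Its $i$th
component is $\gamma^{q_i(w)-q_i(0)}$. It therefore equals
\[
 g=\bigl(\gamma^{-q_1(0)},\gamma^{-q_2(0)},\gamma^{-q_3(0)}\bigr)
\]
exactly when $w$ is a common zero of $q_1,q_2,q_3$.

\step{Repeated exponents}
Put $e=t-s+1$. Write the $e$ linear equations $y_1=a$ and $y_j=y_{\iota(j)}$, for $s<j\le t$, as
$My=(a,0,\dots,0)$. The matrix $M\in\Z^{e\times t}$ does not depend on $a$. Let $M_j$ be its $j$th column.
In $\Heis^3\times\Z^e$, the knapsack instance
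\[
 (g_1,M_1)^{y_1}\cdots(g_t,M_t)^{y_t}=\bigl(g,(a,0,\dots,0)\bigr)
\]
has a solution $y\in\N^t$ exactly when $a\in A$.
\end{proof}

\end{document}
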